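\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title[Logarithmic special Lagrangian singularities]{Obstructed cones and logarithmic singularities of special Lagrangian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

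\begin{document}

\begin{abstract}
We construct a special Lagrangian threefold in $\C^3$ with an isolated singularity whose tangent cone has multiplicity one and an embedded torus as its link, and which converges to this cone at the exact rate $1/|\log r|$. Thus special Lagrangian cones in $\C^3$ need not be Jacobi integrable, and singularities modelled on them need not be conical in the sense of Joyce. We obtain the same rate in every dimension $m\geq 3$, and the rate $|\log r|^{-1/2}$ in every dimension $m\geq 4$. We also find explicit cones in $\C^3$ which are isolated because of an obstruction at order three.
\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian submanifold of $\C^m$ is \textit{special} if the form $\Omega=dz_1\wedge\dots\wedge dz_m$ has constant phase along it. Such submanifolds were introduced by Harvey and Lawson \cite{HL}, who showed that they minimise area. Their simplest singularities are those with a tangent cone $\bC$ of multiplicity one whose link $\Sigma=\bC\cap S^{2m-1}$ is smooth and embedded. By Simon's theorem \cite{Si}, the tangent cone at such a point is unique. The deformation and gluing theory of Joyce \cite{J1,J2} requires more: the singularity must be \textit{conical}, which implies that
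\[ d(r):=r^{-1}\sup_{z\in M,\ |z|=r}\dist(z,\bC) \]
decays like a positive power of $r$. Here $M$ is the submanifold, with its singularity at the origin. Joyce proved that the singularity is conical if $\bC$ is \textit{Jacobi integrable}, that is, if every infinitesimal deformation of $\bC$ as a special Lagrangian cone is tangent to a smooth family of such cones \cite[Definition 6.7, Theorem 6.8]{J1}.

In this paper we ask whether integrability and power decay can fail in dimension three. This is the dimension relevant to Calabi--Yau threefolds. It is also the lowest in which failure is possible, since two-dimensional area-minimising currents converge to their tangent cones at a power rate \cite{W}.

Let $M$ be a smooth, properly embedded special Lagrangian submanifold of $B_1\setminus\{0\}\subset\C^m$. We say that $M$ has a \textit{logarithmic singularity of order $\gamma$} with link $\Sigma$ if, as $r\to0$,
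\begin{itemize}
\item $r^{-1}M$ converges smoothly away from the origin, with multiplicity one, to the cone over a closed embedded submanifold $\Sigma\subset S^{2m-1}$;
\item $|\log r|^{\gamma}\,d(r)$ converges to a finite, positive limit.
\end{itemize}
Such an $M$ defines a calibrated integral current without boundary in $B_1$, and its singularity is not conical. Our main theorem is the following.

\begin{theorem}\label{thm:main1}
There is a special Lagrangian threefold in $\C^3$ with a logarithmic singularity of order $1$, whose link is an embedded torus. The same holds in $\C^m$ for every $m\geq3$. The tangent cones are not Jacobi integrable.
\end{theorem}

An obstruction of higher order gives slower convergence.

\begin{theorem}\label{thm:main2}
For every $m\geq4$ there is a special Lagrangian submanifold of $\C^m$ with a logarithmic singularity of order $\frac12$, whose link is an embedded torus.
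\end{theorem}

Integrability also fails for some of the best known cones in $\C^3$. For coprime integers $0<a<b$, let $\lambda=(a,b,-a-b)$ and
\begin{equation}\label{eq:quadric}
\Lambda_{a,b}=\Big\{(e^{i\lambda_js}x_j)_{j=1}^3 : s\in\R,\ x\in S^2,\ \sum\lambda_jx_j^2=0,\ x_3>0\Big\}.
\end{equation}
These tori are links of special Lagrangian cones \cite{Ha,J3}. For infinitely many of them we prove a quantitative rigidity theorem in the presence of non-integrable deformations.

\begin{theorem}\label{thm:main3}
The cone over $\Lambda=\Lambda_{a,b}$ is Jacobi integrable if and only if $a^2+ab+b^2$ is not a perfect square. Suppose that it is a square, and fix $\alpha\in(0,1)$. There exist $C,\eps_0>0$ such that for any Legendrian surface $\Lambda'$ which is $\eps_0$-close to $\Lambda$ in $C^{1,\alpha}$, there is $g\in\SU(3)$ with
\[ \dist_{C^{1,\alpha}}(g\Lambda',\Lambda)^3\leq C\|\Theta'\|_{C^{0,\alpha}}. \]
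Here $\Theta'$ is the Lagrangian angle of the cone over $\Lambda'$, relative to that of $\Lambda$. In particular the cone over $\Lambda$ is isolated among special Lagrangian cones, up to unitary transformations.
\end{theorem}

The square condition holds for $(a,b)=(3,5)$, and whenever $(a,b)$ is proportional to $(2j+1,j^2-1)$ for an integer $j\geq3$.

\subsection*{Background}

Allard and Almgren \cite{AA} proved power decay towards integrable minimal cones. Adams and Simon \cite{AS} showed that non-integrability, together with a sign condition, produces logarithmically convergent solutions of geometric variational problems. To apply their idea in a given geometry one needs an obstructed cone, and hence an exact coincidence in the spectrum of its link.

Joyce \cite[Section 3.2]{J2} observed such a coincidence for the Harvey--Lawson cones in $\C^8$ and $\C^9$, and guessed that they are not Jacobi integrable. Chen and Lien \cite{CL} recently proved this, and constructed special Lagrangians converging logarithmically to these two cones. Theirs is the closest work to the present paper. In every other dimension the Harvey--Lawson cone is integrable \cite{J2}, so different cones are needed. To our knowledge, neither a non-integrable special Lagrangian cone with embedded link nor a logarithmic singularity was known in $\C^3$. Integrability appears as a hypothesis there, for instance in the recent uniqueness theorem of Li \cite{Li} for immersed links.

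\subsection*{Deformation theory for cones}

Lagrangian cones near $\bC$ are parametrised by functions $u$ on $\Sigma$, and the special ones solve an equation $\Theta(u)=0$ with linearisation $L=\Delta+2m$. We call the elements of $\cK=\ker L$ \textit{Jacobi deformations}. Rotations in $\SU(m)$ generate the subspace $\cK_0$, which consists of the restrictions of trace-free Hermitian forms.

We study $\Theta$ by the method that Sun and Zhu \cite{SZ} used for Ricci solitons, which has antecedents in \cite{Ko,Kr,ELS}. The quadratic term of $\Theta$, projected to $\cK$, is an obstruction $P_2$ of order two. If it vanishes, one solves an inhomogeneous equation for the second order correction, and inserts the solution into the next term to get an obstruction $P_3$ of order three. If $P_3$ has no nontrivial zeros modulo symmetries, a cubic rigidity estimate follows as in \cite{SZ}. If the first obstruction has a negative direction, it drives a slowly converging solution as in \cite{AS}.

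\subsection*{Proof strategy}

The main new point is a source of Jacobi deformations. The operator $L$ depends only on the induced metric of $\Sigma$, whereas the obstructions also depend on the second fundamental form. So if $\Sigma$ has an intrinsic isometry which does not extend to the sphere, then the pullback of $\cK_0$ consists of exact Jacobi deformations, and these may be obstructed.

For Theorem \ref{thm:main1}, we perturb a high covering of the Clifford torus by a small hexagonal pattern. The Gauss equation forces the induced metric to have a reflection symmetry which the immersion does not have. We choose the covering by means of a Pell equation, so that the reflection descends to the torus and the perturbation separates all the sheets. The reflected rotations are then obstructed at order two.

For Theorem \ref{thm:main2}, the isometry reverses the flat factor of a product. The reflected rotations are now unobstructed at order two, and we find an exact formula for the obstruction at order three. For Theorem \ref{thm:main3}, we read off the third order obstruction from an explicit family of approximate solutions.

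\subsection*{Organisation of the paper}

Section \ref{sec:prelim} introduces coordinates on the space of Lagrangians near a cone, and Section \ref{sec:var} computes the variations of the angle. The hexagonal tori are constructed in Section \ref{sec:hex}. Section \ref{sec:third} treats the tori $\Lambda_{a,b}$ and the products. In Section \ref{sec:holder} we pass from the formal obstructions to the three theorems, using linear estimates proved in Appendix \ref{sec:linear}.

\section{Preliminaries}\label{sec:prelim}

Let $\bC\subset\C^m\setminus\{0\}$ be a special Lagrangian cone with closed connected link $\Sigma$. We multiply $\Omega$ by a constant so that $\bC$ has phase zero. We write $z$ for the position vector, $r=|z|$, $J$ for the complex structure, and $\Delta=\div\nabla$. Integrals over closed manifolds, and the $L^2$ products they define, are normalised to have total mass one.

The second fundamental form of $\bC$ is $JA(\cdot,\cdot)$, where $A(X,Y,Z)=\langle A(X,Y),Z\rangle$ is a symmetric, trace-free cubic form. We put $A_X=A(X,\cdot)$. The Codazzi equation says that $\nabla A$ is symmetric, so $\div A=0$. Since $A_z=0$, we also regard $A$ as a tensor on $\Sigma$.

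Let $U$ be a function on an open subset of $\bC$, with $r^{-1}|\nabla U|+|\nabla^2U|$ small. Let $Y$ be the unique small tangent field solving the first equation below, and define the \textit{graph} $X$ of $U$ by the second:
\begin{equation}\label{eq:graph}
Y=\nabla U+\tfrac12A(Y,Y),\qquad X=z+JY.
\end{equation}

\begin{lemma}\label{lem:chart}
The graph of $U$ is a Lagrangian immersion with angle
\begin{equation}\label{eq:angle}
\Theta=\Im\tr\log(1-A_Y+i\nabla Y).
\end{equation}
Every Lagrangian cone whose link is $C^1$-close to $\Sigma$ is the graph of $r^2u$ for a unique small function $u$ on $\Sigma$. For a variation through such cones, with velocity $\dot X$, we have $\dot u=\frac12\langle\dot X,JX\rangle$ at $r=1$.
\end{lemma}

\begin{proof}
For any tangent field $Y$, the map $X=z+JY$ has $dX(e)=(1-A_Y)e+J\nabla_eY$. This gives (\ref{eq:angle}), and also
\[ \langle JX,dX\rangle=d\langle z,Y\rangle-2\big(Y-\tfrac12A(Y,Y)\big)^\flat. \]
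Under (\ref{eq:graph}) this form is exact, so $X$ is Lagrangian. A nearby cone is a normal graph with $Y$ homogeneous of degree one, and it is Lagrangian exactly when $\langle JX,dX\rangle=0$. This is (\ref{eq:graph}) with $U=\frac12\langle z,Y\rangle$. Finally $\langle J\dot Y,JX\rangle=\langle\dot Y,z\rangle=2\dot U$, and velocities tangent to the graph are orthogonal to $JX$.
\end{proof}

We write $\Theta(u)$ for the angle of the graph of $r^2u$. It is a function on $\Sigma$ which depends analytically on the $2$-jet of $u$.

\section{Variations}\label{sec:var}

\subsection{Variations of the angle}

\begin{lemma}\label{lem:expansion}
We have $\Theta(u)=Lu+\Theta_2(u)+\Theta_3(u)+\cdots$, where $L=\Delta+2m$ and
\begin{align*}
\Theta_2(u)&=\div A(\nabla u,\nabla u),\\
\Theta_3(u)&=\div(A_{\nabla u}^2\nabla u)+\tr\big(A_{\nabla u}^2(\nabla^2u+2u)\big)-\tfrac13\tr\big(\Hess_\bC(r^2u)\big)^3.
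\end{align*}
\end{lemma}

\begin{proof}
Up to terms of order four, (\ref{eq:angle}) equals
\[ \div Y+\tr(A_Y\nabla Y)+\tr(A_Y^2\nabla Y)-\tfrac13\tr(\nabla Y)^3. \]
As $\div A=0$, we have $\div A(Y,Y)=2\tr(A_Y\nabla Y)$. So the first two terms sum to $\Delta_\bC U+\div A(Y,Y)$. Now substitute $Y=\nabla U+\frac12A(\nabla U,\nabla U)+\cdots$ and $U=r^2u$.
\end{proof}

We also write $\Theta_2(\cdot,\cdot)$ for the associated symmetric bilinear map. Then
\[ \langle\Theta_2(u_1,u_2),u_3\rangle=-\cT(u_1,u_2,u_3),\qquad \cT(u_1,u_2,u_3):=\int A(\nabla u_1,\nabla u_2,\nabla u_3). \]

\subsection{The obstructions}

Let $\pi_\cK$ be the $L^2$ projection to $\cK$, and $L^{-1}$ the inverse of $L$ on $\cK^\perp$. For $v\in\cK$ define
\begin{align*}
P_2(v)&=\pi_\cK\Theta_2(v),& w(v)&=-L^{-1}(1-\pi_\cK)\Theta_2(v),\\
P_3(v)&=\pi_\cK\big(\Theta_3(v)+2\Theta_2(v,w(v))\big),& q(v)&=\langle P_3(v),v\rangle.
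\end{align*}
If $P_2(v)=0$, then Lemma \ref{lem:expansion} gives
\begin{equation}\label{eq:q}
\begin{split}
q(v)={}&-2\langle\Theta_2(v),L^{-1}\Theta_2(v)\rangle-\int|A(\nabla v,\nabla v)|^2\\
&+\int v\tr\big(A_{\nabla v}^2(\nabla^2v+2v)\big)-\frac13\int v\tr\big(\Hess_\bC(r^2v)\big)^3.
\end{split}
\end{equation}

\begin{lemma}\label{lem:obs}
\begin{enumerate}
\item On $\cK$, the maps $P_2$ and $P_3$ are the gradients of $-\frac13\cT(v,v,v)$ and $\frac14q(v)$ respectively.
\item If $\kappa\in\cK_0$ and $v,v'\in\cK$, then $\cT(\kappa,v,v')=0$.
\item Let $u_\eps=\eps v+O(\eps^2)$ be a smooth family with $\Theta(u_\eps)=\eps^3Z+O(\eps^4)$. Then $v\in\cK$, $P_2(v)=0$ and $q(v)=\langle Z,v\rangle$.
\end{enumerate}
In particular $P_2(v)=0$ and $q(v)=0$ for every integrable $v$, and so for every $v\in\cK_0$.
\end{lemma}

\begin{proof}
Let $\beta=\iota_z\Omega$, so that $d\beta=m\Omega$. Let $W(u)$ be the integral of $\Re\beta$ over the link of the graph of $r^2u$. Suppose a Legendrian moves with velocity $V=hJz+V'$, where $V'$ lies in the contact plane. The contact plane is the complex span of the tangent plane, so $\iota_V\Omega$ restricts to $ih\beta$. Hence $\dot W$ is the integral of $-mh\Im\beta$. By Lemma \ref{lem:chart}, $h=2\dot u/|X|^2$. Thus, up to a constant factor, the $L^2$ gradient of $W$ is
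\[ \Phi(u)=|X|^{-m-2}\Im\det(1-A_Y+i\nabla Y)=\big(1+O(\|u\|_{C^2}^2)\big)\sin\Theta(u), \]
where we used $\tr A_Y=0$. For $v\in\cK$ it follows that
\[ \Phi(\eps v)=\eps^2\Theta_2(v)+\eps^3\Theta_3(v)+O(\eps^4). \]

Therefore $\pi_\cK\Theta_3$ is the gradient of $\frac14\langle\Theta_3(v),v\rangle$ on $\cK$. By the symmetry of $\cT$, the map $2\pi_\cK\Theta_2(v,w(v))$ is the gradient of $\frac12\langle\Theta_2(v),w(v)\rangle$, and $P_2$ is the gradient of $-\frac13\cT(v,v,v)$. This proves (1).

The functional $W$ is $\SU(m)$-invariant, and the rotation which generates $\kappa$ moves $u=\eps v$ with velocity $\kappa+O(\eps)$. So $\langle\Phi(\eps v),\kappa+O(\eps)\rangle=0$. The term of order $\eps^2$ gives (2) after polarisation.

For (3), write $u_\eps=\eps v+\eps^2w'+\eps^3w''+\cdots$. Then
\[ Lv=0,\qquad Lw'+\Theta_2(v)=0,\qquad Lw''+2\Theta_2(v,w')+\Theta_3(v)=Z. \]
So $P_2(v)=0$ and $w'-w(v)\in\cK$. Pair the last equation with $v$, and note that $\langle\Theta_2(v,w'),v\rangle=\langle\Theta_2(v),w'\rangle=\langle\Theta_2(v),w(v)\rangle$.
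\end{proof}

\section{Tori with a hidden reflection}\label{sec:hex}

In this section we construct embedded links in $S^5$ with $P_2\not\equiv0$.

Let $\Pi=\{\theta\in\R^3:\sum\theta_j=0\}$ and $\Gamma=\Pi\cap2\pi\Z^3$. The Clifford torus is the embedding $\theta\mapsto3^{-1/2}(e^{i\theta_j})_j$ of $\Pi/\Gamma$. Its metric is $\frac13\sum d\theta_j^2$, and its cubic form is $\frac13\sum d\theta_j^3$. For $k,k',k''\in\Pi$ we therefore have
\begin{equation}\label{eq:flat}
\begin{gathered}
Le^{ik\cdot\theta}=3(2-|k|^2)e^{ik\cdot\theta},\\
A\big(\nabla(k\cdot\theta),\nabla(k'\cdot\theta),\nabla(k''\cdot\theta)\big)=9\sum_jk_jk_j'k_j''.
\end{gathered}
\end{equation}
The operator $\Theta$ is local, so it acts on small functions on the universal cover $\Pi$.

\subsection{Hexagonal solutions}

For $0\neq k\in\Pi$ let $k^1=k$, $k^2=(k_2,k_3,k_1)$ and $k^3=(k_3,k_1,k_2)$. The map
\[ \xi:\Pi\to\Pi,\qquad \xi_a(\theta)=k^a\cdot\theta, \]
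is a similarity, and we use $\xi$ as a new coordinate. Let $T$ be the torus $\Pi/\Gamma$ in the variable $\xi$, and let $\sigma$ be the cyclic permutation of the $\xi_a$. When $|k|^2=2$, the Clifford metric becomes $g_0=\frac19\sum d\xi_a^2$. The kernel of $\Delta_{g_0}+6$ on $T$ is spanned by the six functions $e^{\pm i\xi_a}$. Put
\[ f_0=\sin\xi_1+\sin\xi_2+\sin\xi_3,\qquad k_*=(1,2,-3)/\sqrt7. \]
The next lemma is a bifurcation from a simple eigenvalue, in the manner of \cite{CR}.

\begin{lemma}\label{lem:bif}
For $k$ near $k_*$ with $|k|^2\neq2$, there are $\eps\neq0$ and a smooth $\sigma$-invariant function $h$ on $T$ such that $u=\eps(f_0+h)$ solves $\Theta(u)=0$, and
\[ |\eps|+\|h\|_{C^{5,\alpha}}\leq C\big||k|^2-2\big|. \]
\end{lemma}

\begin{proof}
The operator $\Theta$ commutes with translations and cyclic permutations. The isometry $\theta\mapsto-\theta$ reverses $A$, so by (\ref{eq:graph}) and (\ref{eq:angle}) it also maps odd functions to odd functions. We work with odd, $\sigma$-invariant functions on $T$. In this class the kernel of $L$ at $k=k_*$ is $\R f_0$.

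For $h\perp f_0$ in $C^{5,\alpha}$, the map $(\eps,h,k)\mapsto\eps^{-1}\Theta(\eps(f_0+h))\in C^{3,\alpha}$ extends smoothly to $\eps=0$. It vanishes at $(0,0,k)$ when $|k|^2=2$. Its derivative in $(\eps,h)$ at $(0,0,k_*)$ is $(\dot\eps,\dot h)\mapsto\dot\eps\,\Theta_2(f_0)+L\dot h$. This is an isomorphism, because (\ref{eq:flat}) gives
\[ \cT(f_0,f_0,f_0)=54\sum_jk^1_jk^2_jk^3_j\int\cos\xi_1\cos\xi_2\cos\xi_3=\frac{81}{2}k_1k_2k_3\neq0. \]
The implicit function theorem gives $(\eps,h)$ as a smooth function of $k$ which vanishes when $|k|^2=2$. If $\eps=0$ then $L(f_0+h)=0$, and the $f_0$ component of this equation forces $|k|^2=2$. Smoothness of $h$ follows from elliptic regularity.
\end{proof}

Let $x:\Pi\to S^5$ be the link of the graph of $r^2u$. It satisfies
\begin{equation}\label{eq:equiv}
x(\theta+\ell)=\operatorname{diag}(e^{i\ell_j})\,x(\theta)\qquad\text{whenever }\xi(\ell)\in\Gamma.
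\end{equation}

\subsection{Closing the torus}

The equations
\[ (14t+5)+N\sqrt{28}=5(127+24\sqrt{28})^j,\qquad j=1,2,\dots \]
define a sequence of pairs of positive integers $(t,N)$, since $127\equiv1$ modulo $14$. Taking norms gives $(14t+5)^2-28N^2=25$, that is,
\[ n:=7t^2+5t+1=N^2+1. \]
In particular $n$ is coprime to $3N$. From now on $t$ is a large member of this sequence, and
\[ p=(t,\,2t+1,\,-3t-1),\qquad k=\frac Nn\,p. \]
Then $|p|^2=2n$ and $|k|^2=2-2/n$, and $k\to k_*$ as $t\to\infty$. So Lemma \ref{lem:bif} applies, and
\begin{equation}\label{eq:small}
|\eps|+\|h\|_{C^{5,\alpha}}\leq Ct^{-2}.
\end{equation}

Let $\Gamma_0\subset\Gamma$ be generated by the cyclic permutations $2\pi p^a$ of $2\pi p$. It is similar to $\Gamma$ with ratio $\sqrt n$, so it has index $n$. Since $p^a\cdot p^b=-n$ for $a\neq b$,
\begin{equation}\label{eq:lattice}
\xi(\Gamma_0)\text{ is generated by the permutations of }2\pi N(2,-1,-1).
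\end{equation}
By (\ref{eq:equiv}), $x$ descends to an immersion of the torus $\Sigma_t=\Pi/\Gamma_0$.

The map $\xi$ induces a homomorphism $\Gamma/\Gamma_0\to T$, whose image $H$ is $\sigma$-invariant. We compute
\[ \xi\big(2\pi(-5,4,1)\big)=3N\delta_0,\qquad \delta_0:=\frac{2\pi}{n}(1,\,-7t-3,\,7t+2). \]
This element has order $n$ in $T$. Hence the homomorphism is injective, and $H$ is generated by $\delta_0$.

\subsection{Embeddedness}

In this subsection, for $\delta\in T$ we write $|\delta_a|$ for the distance from $\delta_a$ to $2\pi\Z$, and $|\delta|=\max_a|\delta_a|$. Since $\sum\delta_a=0$, at least two of the $|\delta_a|$ are at least $|\delta|/2$.

\begin{lemma}\label{lem:jets}
Let $h$ be $\sigma$-invariant with $\|h\|_{C^3}\leq\eta$, where $\eta$ is small. Suppose that $f_0+h$ has the same value and the same differential at two points of $T$ with difference $\delta\neq0$. Then
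\[ \min_a|\delta_a|\leq C\big(\eta|\delta|+\eta^2|\delta|^{-1}\big). \]
\end{lemma}

\begin{proof}
Write the points as $\zeta\pm\beta$ with $\zeta,\beta\in\Pi$, so that $\delta=2\beta$ in $T$. Put
\[ X_a+iY_a=e^{i\zeta_a}\sin\beta_a. \]
The modulus of this number is comparable to $|\delta_a|$. Between the two points, $f_0$ changes by $2\sum X_a$ and $df_0$ changes by $-2\sum Y_a\,d\xi_a$, while $h$ and $dh$ change by $O(\eta|\delta|)$. The only relation among the $d\xi_a$ is $\sum d\xi_a=0$. So for some $Y_0\in\R$,
\[ \sum X_a=O(\eta|\delta|),\qquad Y_a=Y_0+O(\eta|\delta|). \]
The product $\prod(X_a+iY_a)$ is real because $\sum\zeta_a=0$. Its imaginary part gives
\[ Y_0\Big(\tfrac12\sum X_a^2+Y_0^2\Big)=O(\eta|\delta|^3). \]
The bracket is comparable to $|\delta|^2$, so $Y_a=O(\eta|\delta|)$ for all $a$. Hence $\sin\zeta_a=O(\eta)$ for at least two indices, and $\zeta$ lies within $O(\eta)$ of $\frac12\Gamma$. Shifting $\zeta$ and $\beta$ by the same element of $\frac12\Gamma$ does not change the two points, so we may assume that $\zeta=O(\eta)$. Then
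\begin{align*}
f_0(\zeta+\beta)-f_0(\zeta-\beta)&=2\sum\sin\beta_a+O(\eta^2|\delta|)\\
&=-8\prod\sin(\beta_a/2)+O(\eta^2|\delta|).
\end{align*}
The product has modulus at least $c|\beta|^2\min_a|\delta_a|$. On the other hand,
\[ h(\zeta+\beta)-h(\zeta-\beta)=O\big(\eta^2|\delta|+\eta|\delta||\beta|^2\big). \]
Indeed, for $|\beta|\geq1$ this follows from the Lipschitz bound. For $|\beta|<1$ we have $|\delta|=2|\beta|$, and it follows from Taylor expansion at $\zeta$, since $\sigma$-invariance gives $dh(0)=0$ and so $dh(\zeta)=O(\eta^2)$.

The two differences sum to zero. Dividing by $|\beta|^2\geq|\delta|^2/4$ gives the result.
\end{proof}

\begin{proposition}\label{prop:embedded}
For large $t$, the map $x:\Sigma_t\to S^5$ is an embedding.
\end{proposition}

\begin{proof}
The graph of $r^2u$ lies in a fixed conical tubular neighbourhood of the Clifford cone. So two of its points coincide only if they have the same foot point and the same vector $Y$, and hence the same $1$-jet of $u$. As $\eps\neq0$ and $\Gamma/\Gamma_0\to H$ is injective, a double point gives $\delta\in H\setminus\{0\}$ to which Lemma \ref{lem:jets} applies. By (\ref{eq:small}) we may take $\eta=Ct^{-2}$.

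After a cyclic permutation, $|\delta_1|$ is the least of the $|\delta_a|$. Write $\delta=j\delta_0$ with $0<|j|\leq n/2$. Then $|\delta_1|=2\pi|j|/n$ and $|\delta|\leq C|j|/t$. Also $|\delta|\geq c/t$: this bound holds for $|\delta_3|$ if $|j|(7t+2)\leq n/2$, and for $|\delta_1|$ otherwise. The lemma now gives
\[ |j|\,t^{-2}\leq C\big(|j|\,t^{-3}+t^{-3}\big), \]
which is false for large $t$.
\end{proof}

\subsection{The hidden reflection}

Let $\rho$ be the transposition of $\xi_2$ and $\xi_3$. In the coordinate $\theta$, it is the reflection of $\Pi$ in the line $\R k$. Let $g$ be the metric induced by $x$ on the $\xi$-plane.

\begin{proposition}\label{prop:reflection}
For large $t$ there is an isometry $R$ of $g$ with $R(\xi+\ell)=R(\xi)+\rho\ell$ for all $\ell\in\Gamma$. It descends to $\Sigma_t$, and $R\to\rho$ in $C^1$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By (\ref{eq:equiv}), the metric $g$ and the cubic form $A$ of $x$ descend to $T$. They are $\sigma$-invariant, and converge in $C^2$ to those of the Clifford torus.

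Integrate the $g$-harmonic representatives of the classes $[d\xi_a]$, starting from $0$. This gives the Abel--Jacobi map $\Xi:T\to T$. It is a diffeomorphism homotopic to the identity, and it takes $[g]$ to a translation-invariant conformal structure. It commutes with $\sigma$, so this structure is $\sigma$-invariant and must be $[g_0]$. Thus $\Xi_*g=e^{2\phi}g_0$, with $\phi$ invariant under $\sigma$. As $t\to\infty$, elliptic estimates give $\Xi\to\mathrm{id}$ in $C^2$, and so $\phi\to0$ uniformly.

Since $A$ is trace-free and divergence-free, it is the real part of a holomorphic cubic differential. So $\Xi_*A$ has constant coefficients. The Gauss equation $K_g=1-\frac12|A|_g^2$ therefore reads
\[ \Delta_{g_0}\phi+e^{2\phi}-c\,e^{-4\phi}=0 \]
for a constant $c$, with $c\to1$. The function $\phi\circ\rho$ solves the same equation. Hence $\chi=\phi-\phi\circ\rho$ solves
\[ (\Delta_{g_0}+6+V)\chi=0,\qquad \|V\|_{C^0}\to0. \]
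Now $\chi$ is $\sigma$-invariant and odd under $\rho$. The $\sigma$-invariant part of $\ker(\Delta_{g_0}+6)$ is spanned by $\sum\cos\xi_a$ and $\sum\sin\xi_a$, which are even under $\rho$. So $\chi$ is orthogonal to the kernel, and $\|\chi\|_{L^2}\leq C\|V\|_{C^0}\|\chi\|_{L^2}$. Thus $\chi=0$ for large $t$.

Let $R$ be the lift of $\Xi^{-1}\rho\,\Xi$ which fixes $0$. By (\ref{eq:lattice}), $\rho$ preserves $\xi(\Gamma_0)$, so $R$ descends to $\Sigma_t$.
\end{proof}

\subsection{Formal obstruction}

Let $\omega=e^{2\pi i/3}$.

\begin{theorem}\label{thm:hex}
For large $t$, the embedded torus $\Sigma_t$ is invariant under multiplication by $\omega$, and has an $\omega$-invariant Jacobi deformation $v$ with $\cT(v,v,v)\neq0$.
\end{theorem}

\begin{proof}
Since $R$ is an isometry of $\Sigma_t$, the functions
\[ v_1=(x_1\bar x_2)\circ R,\qquad v_2=(x_2\bar x_3)\circ R,\qquad v_3=(x_3\bar x_1)\circ R \]
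belong to $\cK\otimes\C$. By (\ref{eq:equiv}), translating $\xi$ by an element of $\Gamma$ multiplies them by three constants whose product is $1$. So $A(\nabla v_1,\nabla v_2,\nabla v_3)$ descends to the fixed torus $T$, and we may pass to the limit in its mean value.

As $t\to\infty$, $v_a$ converges locally in $C^1$ to $\frac13e^{ir^a\cdot\theta}$. Here $r^1,r^2,r^3$ are the reflections of $(1,-1,0)$, $(0,1,-1)$, $(-1,0,1)$ in the line $\R k_*$, namely
\[ r^1=\tfrac17(-8,5,3),\qquad r^2=\tfrac17(5,3,-8),\qquad r^3=\tfrac17(3,-8,5). \]
By (\ref{eq:flat}),
\[ \cT(v_1,v_2,v_3)\longrightarrow-\frac i3\sum_jr^1_jr^2_jr^3_j=\frac{120\,i}{343}\neq0. \]
By polarisation, some real linear combination $v$ of the $\Re v_a$ and $\Im v_a$ has $\cT(v,v,v)\neq0$.

Finally let $\ell=\frac{2\pi}3(p^1-p^2)$, so that $\xi(\ell)=2\pi N(1,-1,0)$. Every entry of $p^1-p^2$ is congruent to $-(t+1)$ modulo $3$, and $(t+1)^2\equiv n\not\equiv0$. By (\ref{eq:equiv}), translation by $\ell$ multiplies $x$ by $\omega$ or $\bar\omega$, and so does translation by any cyclic permutation of $\ell$. Thus $\omega\Sigma_t=\Sigma_t$, and the $x_i\bar x_j$ are $N\Gamma$-periodic in $\xi$. Since $\rho$ preserves $N\Gamma$, so are the $v_a$. In particular they are $\omega$-invariant.
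\end{proof}

\section{Specialising to quadric tori and products}\label{sec:third}

\subsection{Jacobi deformations on the tori $\Lambda_{a,b}$}

With $\lambda=(a,b,-a-b)$, let
\[ s_k=\sum\lambda_j^k,\qquad l=\sqrt{2s_2}=2\sqrt{a^2+ab+b^2},\qquad y=\sum\lambda_j^2x_j^2. \]
Note that $s_3=3\lambda_1\lambda_2\lambda_3\neq0$ and $s_4=s_2^2/2$. Also $l$ is even if it is an integer. Let $Q\subset S^2$ be the closed curve $\{\sum\lambda_jx_j^2=0,\ x_3>0\}$.

\begin{lemma}\label{lem:quadric-emb}
The surface $\Lambda_{a,b}$ is an embedded torus, and $\Lambda_{1,2}\cap\omega\Lambda_{1,2}=\emptyset$.
\end{lemma}

\begin{proof}
Formula (\ref{eq:quadric}) defines an immersion of $(\R/2\pi\Z)\times Q$. Suppose that two points have the same image, and that their first coordinates differ by $s$. Since $x_3>0$ and $(x_1,x_2)\neq0$, we have $e^{i(a+b)s}=1$, and $e^{ias}$ or $e^{ibs}$ is real. Hence $e^{is}=\pm1$. So the immersion is injective if $a+b$ is odd. If $a+b$ is even, it induces an embedding of the quotient by the free involution $(s,x)\mapsto(s+\pi,-x_1,-x_2,x_3)$.

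Similarly, a point of $\Lambda_{1,2}\cap\omega\Lambda_{1,2}$ gives $s$ with $\omega=e^{3is}$, and with $e^{4is}$ or $e^{5is}$ real. Then $\omega^8=1$ or $\omega^{10}=1$, which is false.
\end{proof}

\begin{lemma}\label{lem:kernel}
On $\Lambda_{a,b}$ we have $\cK=\cK_0$ if $l\notin\Z$. If $l\in\Z$, then $\cK$ is the orthogonal sum of $\cK_0$ and $\cK_1=\operatorname{span}(y\cos ls,\ y\sin ls)$.
\end{lemma}

\begin{proof}
Parametrise $Q$ by a time $t$ with $\dot x=x\times(\lambda_jx_j)_j$. The metric is then $y(ds^2+dt^2)$. So $e^{iks}h(t)$ lies in the kernel of $L$ exactly when
\begin{equation}\label{eq:hill}
\ddot h+6yh=k^2h.
\end{equation}
On $Q$ we have $(\lambda_1-\lambda_2)(\lambda_1-\lambda_3)x_1^2=y+\lambda_2\lambda_3$ and $\dot x_1=(\lambda_3-\lambda_2)x_2x_3$, together with the cyclic permutations of these identities. Hence
\[ \dot y^2=-4\prod_{i<j}(y+\lambda_i\lambda_j)=-4y^3+l^2y^2-4(\lambda_1\lambda_2\lambda_3)^2, \]
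and so $\ddot y+6y^2=l^2y$. Thus $y$ and $y-s_2/3$ are eigenfunctions of $\partial_t^2+6y$ on $Q$, with eigenvalues $l^2$ and $0$. The elements $z_i\bar z_j$ of $\cK_0\otimes\C$ give the eigenfunctions $x_ix_j$, with eigenvalues $(\lambda_i-\lambda_j)^2$ for $i<j$. These five eigenvalues are distinct.

By the oscillation theorem for periodic Sturm--Liouville problems \cite[Chapter 8, Theorem 3.1]{CoL}, the eigenvalues satisfy $\mu_0>\mu_1\geq\mu_2>\mu_3\geq\mu_4>\cdots$, and the eigenfunctions of $\mu_{2i-1}$ and $\mu_{2i}$ have exactly $2i$ zeros. The function $y-s_2/3$ is a nonconstant affine function of $x_1^2$, so it has at most four zeros. Hence $\mu_5<0$, and we have found all periodic solutions of (\ref{eq:hill}). Those other than $y$ give elements of $\cK_0\otimes\C$. The functions $ye^{\pm ils}$ are well defined on $\Lambda_{a,b}$ exactly when $l\in\Z$, and are then orthogonal to $\cK_0$.
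\end{proof}

\subsection{Third variation on the tori $\Lambda_{a,b}$}

\begin{proposition}\label{prop:quadric}
If $l\in\Z$, then $P_2\equiv0$ on $\cK$, and there is $c>0$ with $q(v)=c\|v\|_{L^2}^4$ for all $v\in\cK_1$.
\end{proposition}

\begin{proof}
Integration in $s$ shows that $\cT$ vanishes on $\cK_1$. So $P_2\equiv0$ by Lemma \ref{lem:obs}(2).

To find $q$ we use Joyce's ansatz of evolving quadrics \cite{J4}. For functions $\theta_j(s)$ close to $\lambda_js$, the cone
\[ \Big\{(e^{i\theta_j(s)}x_j)_j: x\in\R^3,\ \sum\theta_j'(s)x_j^2=0,\ x_3>0\Big\} \]
is Lagrangian, since $\langle Jz,dz\rangle$ vanishes on it. Remove the phases $e^{i\theta_j}$, and let $\mathbf n=(\theta_j'x_j)_j$. The tangent space is then spanned by the real plane $\mathbf n^\perp$ and by $i\mathbf n+\partial_sx$, where $2\langle\mathbf n,\partial_sx\rangle=-\sum\theta_j''x_j^2$. So the angle relative to $\Lambda_{a,b}$ is
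\[ \Theta=\sum\theta_j+\arctan\frac{\sum\theta_j''x_j^2}{2\sum(\theta_j')^2x_j^2}. \]
Take $\theta_j(0)=0$ and
\[ \theta_j'=\frac{\kappa_j}{1+\kappa_jp(s)},\qquad p=\eps\cos ls+\eps^2B\cos2ls,\qquad B=-\frac{s_3}{6s_2}. \]
Here $\kappa_j=\lambda_j-\frac12\eps^2\lambda_j^3+O(\eps^4)$ is chosen so that $\theta_j'$ has mean $\lambda_j$. Then $\theta_j-\lambda_js$ is $\pi$-periodic, so we obtain a smooth family of Legendrian tori through $\Lambda_{a,b}$. By Lemma \ref{lem:chart}, its initial velocity is $v=-\frac1{2l}y\sin ls$.

Since $\theta_j''=-p'(\theta_j')^2$, we have $\Theta=\sum\theta_j-\arctan(p'/2)$. This is a function of $s$ alone, which vanishes at $s=0$, and
\[ \frac{d\Theta}{ds}=-\frac{\eps^2}2s_3-(s_2-\eps^2s_4)p+s_3p^2-s_4p^3-\frac{p''}2+\frac{p''(p')^2}8+O(\eps^4). \]
The term of order $\eps$ vanishes because $l^2=2s_2$. The term of order $\eps^2$ is $(3s_2B+\frac12s_3)\cos2ls=0$. The term of order $\eps^3$ is a combination of $\cos ls$ and $\cos3ls$, in which the coefficient of $\cos ls$ is
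\[ s_4+s_3B-\frac34s_4-\frac{l^4}{32}=-\frac{s_3^2}{6s_2}. \]
Lemma \ref{lem:obs}(3) now gives
\[ q(v)=\frac{s_3^2}{12s_2l^2}\int y\sin^2ls>0. \]
Translations in $s$ preserve $q$ and act transitively on the unit circle of $\cK_1$.
\end{proof}

\subsection{Products}\label{sec:products}

We use the standard Calabi product construction; see \cite{CLU}. Let $m\geq4$, and let $\Lambda\subset S^5$ be the embedded link of a special Lagrangian cone. Let $\mathbb T$ be the torus of angles $(\theta_0,\dots,\theta_{m-3})$ with $3\theta_0+\theta_1+\dots+\theta_{m-3}=0$ modulo $2\pi$, and consider
\begin{equation}\label{eq:product}
\Lambda\times\mathbb T\to S^{2m-1},\qquad (x,\theta)\mapsto m^{-1/2}\big(\sqrt3e^{i\theta_0}x,\,e^{i\theta_1},\dots,e^{i\theta_{m-3}}\big).
\end{equation}
This is a Legendrian immersion. Its cone is special, since any two of its tangent planes differ by an element of $\SU(3)\cdot\mathbb T\subset\SU(m)$. At two points with the same image, the values of $e^{i\theta_0}$ differ by a power of $\omega$. So (\ref{eq:product}) is an embedding if $\Lambda\cap\omega\Lambda=\emptyset$, and it induces an embedding of $(\Lambda\times\mathbb T)/\Z_3$ if $\omega\Lambda=\Lambda$.

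As polynomials on the tangent space, the metric $g$ and the cubic form $A=A^0+A^1$ are
\begin{equation}\label{eq:product-data}
\begin{gathered}
mg=3g_\Lambda+3d\theta_0^2+\sum_{j\geq1}d\theta_j^2,\\
mA^0=3A_\Lambda,\qquad mA^1=9\,d\theta_0\,g_\Lambda+3d\theta_0^3+\sum_{j\geq1}d\theta_j^3.
\end{gathered}
\end{equation}
Let $\psi=\theta_0-\theta_1$, and let $G\subset\mathbb T$ be the kernel of $e^{i\psi}$. The $G$-invariant functions are the functions $v(x,\psi)$. Writing $D$ for the gradient on $\Lambda$, they satisfy
\begin{equation}\label{eq:product-L}
\nabla v=\frac m3\big(Dv+v_\psi(\partial_{\theta_0}-3\partial_{\theta_1})\big),\qquad Lv=\frac m3(\Delta_\Lambda+4\partial_\psi^2+6)v.
\end{equation}

\subsection{Third variation on products}

Let $\varphi$ be the restriction to $\Lambda$ of a complex linear function on $\C^3$, and put
\[ v_\pm=\varphi e^{\pm i\psi}+\bar\varphi e^{\mp i\psi}. \]
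Then $v_+\in\cK_0$, and $v_-$ is its pullback by the isometry $(x,\theta)\mapsto(x,-\theta)$ of $\Lambda\times\mathbb T$. Let $F=\varphi^2$, and let $F=\sum F_\mu$ be its spectral decomposition, with $\Delta_\Lambda F_\mu=-\mu F_\mu$.

\begin{proposition}\label{prop:product}
We have $P_2(v_-)=0$ and
\[ q(v_-)=\frac{160\,m^3}{27}\sum_\mu\frac{\mu(\mu-6)}{\mu+10}\|F_\mu\|_{L^2}^2. \]
\end{proposition}

\begin{proof}
Write $v=v_+$, $Z_i=A^i(\nabla v,\nabla v)$ and $S_i=\div Z_i$ for $i=0,1$. In the rest of the proof, $\div$, $\Delta$ and the dot product refer to $\Lambda$. Put $Z=A_\Lambda(Dv,Dv)$.

By (\ref{eq:product-data}) and (\ref{eq:product-L}), $A^0_{\nabla v}$ is the trace-free endomorphism $\frac m3(A_\Lambda)_{Dv}$ of $T\Lambda$, extended by zero. For $e\in T\Lambda$ we have $A^1_{\nabla v}e=\frac m3v_\psi e+dv(e)\nabla\theta_0$, and $d\psi(\nabla\theta_0)=\frac m3$. We obtain
\begin{equation}\label{eq:cross}
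\begin{gathered}
S_0=\frac{m^2}9\div Z,\qquad S_1=\frac{m^2}9\Big(2\div(v_\psi Dv)+\partial_\psi\big(|Dv|^2-8v_\psi^2\big)\Big),\\
\langle Z_0,Z_1\rangle=\frac{2m^3}{27}v_\psi\,Z\cdot Dv,\\
\tr\big(A^1_{\nabla v}A^0_{\nabla v}(\nabla^2v+2v)\big)=\frac{m^3}{27}\Big(\frac12v_\psi\div Z+Z\cdot Dv_\psi\Big).
\end{gathered}
\end{equation}
Since $\varphi$ is complex linear, $D^2\varphi=-\varphi g_\Lambda+i(A_\Lambda)_{D\varphi}$. Taking the trace gives $D\varphi\cdot D\varphi=\frac12\Delta F+2F$. Differentiating this identity gives the first equation below, and $\div A_\Lambda=0$ gives the second:
\begin{equation}\label{eq:Aphi}
A_\Lambda(D\varphi,D\varphi)=\frac1{4i}D(\Delta+6)F,\qquad \div A_\Lambda(D\varphi,D\bar\varphi)=0.
\end{equation}
Therefore
\[ S_0=\frac{2m^2}9\Re\Big(\frac{e^{2i\psi}}{4i}\Delta(\Delta+6)F\Big),\qquad S_1=\frac{2m^2}9\Re\Big(2ie^{2i\psi}(\Delta+10)F\Big). \]
On the modes $e^{\pm2i\psi}$, the operator $L$ equals $\frac m3(\Delta-10)$, which is invertible.

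The isometry $\theta\mapsto-\theta$ takes $(v_-,A)$ to $(v,A^0-A^1)$. So $P_2(v_-)=0$, and $q(v_-)$ is given by formula (\ref{eq:q}) for $v$, with the sign of $A^1$ reversed. Subtracting $q(v)=0$ leaves only the cross terms:
\begin{equation}\label{eq:difference}
\begin{split}
q(v_-)={}&8\langle S_0,L^{-1}S_1\rangle+4\int\langle Z_0,Z_1\rangle\\
&-4\int v\tr\big(A^1_{\nabla v}A^0_{\nabla v}(\nabla^2v+2v)\big).
\end{split}
\end{equation}
The first term equals
\[ \frac{8m^3}{27}\sum_\mu\mu(\mu-6)\frac{10-\mu}{10+\mu}\|F_\mu\|^2. \]
By (\ref{eq:cross}) and integration by parts, the other two sum to
\[ \frac{m^3}{27}\int Z\cdot\big(4D(vv_\psi)+6(v_\psi Dv-vDv_\psi)\big). \]
Here $vv_\psi=2\Re(iFe^{2i\psi})$ and $v_\psi Dv-vDv_\psi=2i(\varphi D\bar\varphi-\bar\varphi D\varphi)$. Put
\begin{equation}\label{eq:I}
I=\sum_\mu\mu(\mu-6)\|F_\mu\|^2=\int\big(|\Delta F|^2-6|DF|^2\big).
\end{equation}
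Then (\ref{eq:Aphi}) gives
\begin{align*}
\int Z\cdot D(vv_\psi)&=2\Re\Big(-i\int A_\Lambda(D\varphi,D\varphi)\cdot D\bar F\Big)=\frac I2,\\
\int Z\cdot(v_\psi Dv-vDv_\psi)&=2\Re\Big(-2i\int A_\Lambda(D\varphi,D\varphi)\cdot D\bar F\Big)=I.
\end{align*}
So the last two terms of (\ref{eq:difference}) sum to $\frac{8m^3}{27}I$, and the formula follows.
\end{proof}

\subsection{Formal obstruction}

Let $\cK^G$ denote the $G$-invariant part of $\cK$.

\begin{theorem}\label{thm:product}
For $\Lambda=\Lambda_{1,2}$, the product (\ref{eq:product}) is an embedded torus. Moreover $P_2\equiv0$ on $\cK^G$, and $q(v)<0$ for some $v\in\cK^G$.
\end{theorem}

\begin{proof}
Embeddedness follows from Lemma \ref{lem:quadric-emb}. By (\ref{eq:product-L}), elements of $\cK^G$ contain only the modes $1$ and $e^{\pm i\psi}$. By Lemma \ref{lem:kernel}, those independent of $\psi$ lie in $\cK_0$. Three frequencies $\pm1$ cannot sum to zero, so Lemma \ref{lem:obs}(2) shows that $\cT$ vanishes on $\cK^G$. Since $P_2$ preserves $\cK^G$, it vanishes there.

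For the sign of $q$ we use the identity
\[ \frac{16\mu(\mu-6)}{\mu+10}=\mu(\mu-6)-\frac{\mu(\mu-6)^2}{\mu+10}. \]
Average over $\varphi$, taking its three coefficients to be independent standard complex Gaussians. If $e_1,e_2$ is an orthonormal basis of $T_x\Lambda$, then $(x,e_1,e_2)$ is a unitary basis of $\C^3$. So at $x$, the values $\varphi$, $\varphi_1=d\varphi(e_1)$ and $\varphi_2=d\varphi(e_2)$ are also independent standard complex Gaussians. Now
\[ \Delta F=2\varphi_1^2+2\varphi_2^2-4\varphi^2,\qquad |DF|^2=4|\varphi|^2\big(|\varphi_1|^2+|\varphi_2|^2\big). \]
Hence $|\Delta F|^2$ has mean $48$ and $|DF|^2$ has mean $8$. By (\ref{eq:I}), $I$ has mean zero.

By Proposition \ref{prop:product}, $q(v_-)$ then has negative mean, unless $F_\mu=0$ for all $\varphi$ and all $\mu\neq0,6$. In that case (\ref{eq:Aphi}) gives $A_\Lambda=0$, which is impossible since a torus is not totally geodesic in $S^5$.
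\end{proof}

\section{H\"older theory}\label{sec:holder}

\subsection{Quantitative rigidity}

The argument in this subsection is that of \cite[Section 6]{SZ}.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
If $l\notin\Z$, then $\cK=\cK_0$ and the cone is Jacobi integrable. If $l\in\Z$, it is not, by Proposition \ref{prop:quadric} and Lemma \ref{lem:obs}. Assume that $l\in\Z$.

For $g\in\SU(3)$ near the identity, let $u(g\Lambda')$ be the function given by Lemma \ref{lem:chart}. Choose a subspace of $\mathfrak{su}(3)$ which the infinitesimal action maps isomorphically to $\cK_0$. For $a$ in this subspace, consider the $\cK_0$ component of $u(e^a\Lambda')$. When $\Lambda'=\Lambda$, this is a local diffeomorphism fixing $0$. So by degree theory it has a small zero whenever $\Lambda'$ is close to $\Lambda$. The angle is $\SU(3)$-invariant, so it suffices to show that $\|u\|^3\leq CE$ for small $u\perp\cK_0$, where $\|\cdot\|$ is the $C^{2,\alpha}$ norm and $E=\|\Theta(u)\|_{C^{0,\alpha}}$.

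Let $v=\pi_\cK u\in\cK_1$. The Schauder estimate on $\cK^\perp$ and the first order expansion give
\[ \|u-v\|\leq C(E+\|u\|^2). \]
Write $u=v+w(v)+h$. Since $Lw(v)=-\Theta_2(v)$, the second order expansion gives
\[ \|h\|\leq C\big(E+\|u\|\|u-v\|+\|u\|^3\big)\leq C(E+\|u\|^3). \]
Inserting these bounds in the third order expansion gives $\|P_3(v)\|\leq C(E+\|u\|^4)$. By Proposition \ref{prop:quadric}, $\|P_3(v)\|\geq c\|v\|^3$. Hence $\|u\|^3\leq C(E+\|u\|^4)$, and the last term may be absorbed.

Finally, if $\Theta'$ is constant, then multiplying $\Lambda'$ by a unit scalar makes it zero. This gives the last assertion.
\end{proof}

\subsection{Slowly converging solutions}

The next theorem adapts the idea of Adams and Simon \cite{AS} to our fully nonlinear equation. For the Harvey--Lawson cones in $\C^8$ and $\C^9$, such solutions were constructed in \cite{CL}.

\begin{theorem}\label{thm:slow}
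Let $\Sigma$ be embedded and invariant under a compact group $G\subset\SU(m)$. Suppose that either
\begin{enumerate}
\item $P_2\not\equiv0$ on $\cK^G$, in which case let $d=2$; or
\item $P_2\equiv0$ on $\cK^G$ and $q$ takes a negative value on $\cK^G$, in which case let $d=3$.
\end{enumerate}
Then there is a special Lagrangian with a logarithmic singularity of order $\gamma=1/(d-1)$ and link $\Sigma$.
\end{theorem}

\begin{proof}
Let $\tau=-\log r$ and $U=r^2u(\tau,\cdot)$. Write $'=\partial_\tau$ and $b=m+2$. By (\ref{eq:angle}), the graph of $U$ has phase zero exactly when
\begin{equation}\label{eq:cylinder}
u''-bu'+\Theta(u)+\mathcal R(u)=0.
\end{equation}
Here $\Theta$ acts on each slice $\{\tau\}\times\Sigma$. The remainder $\mathcal R$ is an analytic function of the $2$-jet of $u$, with no explicit dependence on $\tau$. It has no linear part, and it vanishes when the $1$-jet of $u'$ does. All functions below are $G$-invariant.

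\textit{Step 1: the leading term.}
By Lemma \ref{lem:obs}(1), the restriction of $P_d$ to $\cK^G$ is the gradient of a homogeneous polynomial which takes a negative value. Minimise this polynomial on the unit sphere and rescale the minimiser. We obtain $0\neq v_0\in\cK^G$ with $P_d(v_0)=-b\gamma v_0$. As $d\gamma=\gamma+1$, the function $\tau^{-\gamma}v_0$ solves $-bv'+P_d(v)=0$.

Let $B$ be the derivative of $P_d$ at $v_0$, a symmetric endomorphism of $\cK^G$. Fix $\mu,\nu$ with
\[ \gamma<\mu<2\gamma,\qquad \mu+\gamma<\nu<3\gamma,\qquad -b\mu\notin\operatorname{spec}B. \]

\textit{Step 2: the error terms.}
For large $\tau_0$ define
\[ \|f\|_{k,\beta}=\sup_{s\geq\tau_0}s^\beta\|f\|_{C^{k,\alpha}([s,s+1]\times\Sigma)}. \]
We look for a solution of the form
\[ u=v+w(v)+h_2,\qquad v=\tau^{-\gamma}v_0+h_1, \]
where $h_1$ takes values in $\cK^G$ and $\pi_\cK h_2=0$. The pair $h=(h_1,h_2)$ is measured by
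\begin{equation}\label{eq:norm}
\|h\|=\|h_1\|_{0,\mu}+\|h_1'\|_{1,\mu+1}+\|h_2\|_{2,\nu}.
\end{equation}
Define
\begin{equation}\label{eq:D}
\begin{split}
\cD_1h_1&=h_1''-bh_1'+\tau^{-1}B(h_1-h_1'/b),\\
\cD_2h_2&=h_2''-bh_2'+Lh_2,
\end{split}
\end{equation}
and write the left side of (\ref{eq:cylinder}) as $\cD_1h_1+\cD_2h_2+\mathcal E(h)$.

Suppose that $\|h\|\leq2$. The following bounds hold in H\"older norms on unit intervals, uniformly in $\tau_0$. We have $v=O(\tau^{-\gamma})$ and $v',v''=O(\tau^{-\gamma-1})$. For $w=w(v)$ we have $w=O(\tau^{-2\gamma})$ and $w',w''=O(\tau^{-2\gamma-1})$. Hence
\[ \mathcal R(u)=O(\tau^{-2\gamma-1}+\tau^{-\gamma-\nu}). \]
Since $Lw$ cancels $(1-\pi_\cK)\Theta_2(v)$ and $\gamma\leq1$, we get
\[ (1-\pi_\cK)\mathcal E=O(\tau^{-3\gamma}). \]
For the other component, the definition of $P_d$ and Taylor expansion give
\begin{align*}
\pi_\cK\Theta(u)&=P_d(v)+O(\tau^{-2\gamma-1}+\tau^{-\gamma-\nu}),\\
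P_d(v)&=\tau^{-\gamma-1}P_d(v_0)+\tau^{-1}Bh_1+O(\tau^{\gamma-1-2\mu}).
\end{align*}
The terms $(\tau^{-\gamma})''v_0$ and $\tau^{-1}Bh_1'$ are $O(\tau^{-\gamma-2})$. By Step 1,
\[ \pi_\cK\mathcal E=O\big(\tau^{-2\gamma-1}+\tau^{-\gamma-\nu}+\tau^{\gamma-1-2\mu}\big). \]
Each of these three exponents is less than $-\mu-1$, by our choice of $\mu,\nu$ and because $2\gamma\geq1$. So for some $\kappa>0$,
\begin{equation}\label{eq:error}
\|\pi_\cK\mathcal E(h)\|_{0,\mu+1}+\|(1-\pi_\cK)\mathcal E(h)\|_{0,\nu}\leq C\tau_0^{-\kappa}.
\end{equation}
The equation is analytic, so $\mathcal E$ extends holomorphically to complex-valued $h$ with $\|h\|<2$, with the same bound. By the Cauchy estimate, its Lipschitz constant on the unit ball is also $O(\tau_0^{-\kappa})$.

\textit{Step 3: the solution.}
By Lemma \ref{lem:linear}, $\cD_1\oplus\cD_2$ has a right inverse $\mathcal G$ which is bounded from the norm in (\ref{eq:error}) to the norm (\ref{eq:norm}), uniformly in $\tau_0$. For large $\tau_0$, the map $h\mapsto-\mathcal G\mathcal E(h)$ is a contraction of the unit ball. Its fixed point gives a solution of (\ref{eq:cylinder}) with
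\[ u=\tau^{-\gamma}v_0+O(\tau^{-\mu})\quad\text{in }C^{2,\alpha}. \]
By elliptic regularity, $u$ is smooth and all its derivatives tend to zero.

The graph of $U$ is a small normal graph over the embedded cone $\bC$. So it is embedded, and its dilations converge smoothly to $\bC$ with multiplicity one. Moreover $|X|/r\to1$, and
\[ r^{-1}\dist(X,\bC)=r^{-1}|Y|=\tau^{-\gamma}\Big(\sqrt{4v_0^2+|\nabla v_0|^2}+o(1)\Big). \]
Thus $|\log r|^\gamma d(r)\to\max\sqrt{4v_0^2+|\nabla v_0|^2}>0$. Restrict the graph to a small ball and dilate that ball to $B_1$. This does not change the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
For $m=3$, take $\Sigma=\Sigma_t$ and $v$ from Theorem \ref{thm:hex}. For $m\geq4$, take $\Sigma=(\Sigma_t\times\mathbb T)/\Z_3$, embedded as in Section \ref{sec:products}. This is a torus, because $\Z_3$ acts by translations. The $\omega$-invariant function $v$ descends to $\Sigma$. It lies in $\cK$ by (\ref{eq:product-L}), and $\cT(v,v,v)\neq0$ by (\ref{eq:product-data}).

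In both cases $P_2(v)\neq0$, so the cone is not Jacobi integrable by Lemma \ref{lem:obs}. Theorem \ref{thm:slow}(1), with $G$ trivial, gives the singularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Combine Theorem \ref{thm:product} with Theorem \ref{thm:slow}(2).
\end{proof}

\appendix

\section{Linear estimates on the cylinder}\label{sec:linear}

We keep the notation of the proof of Theorem \ref{thm:slow}.

\begin{lemma}\label{lem:linear}
The operators (\ref{eq:D}) have linear right inverses $f_1\mapsto h_1$ and $f_2\mapsto h_2$ with
\[ \|h_1\|_{0,\mu}+\|h_1'\|_{1,\mu+1}\leq C\|f_1\|_{0,\mu+1},\qquad \|h_2\|_{2,\nu}\leq C\|f_2\|_{0,\nu}, \]
where $C$ is independent of $\tau_0\geq2$.
\end{lemma}

\begin{proof}
With $\zeta=h_1-h_1'/b$, the first equation is $-b\zeta'+\tau^{-1}B\zeta=f_1$. On the eigenspace of $B$ with eigenvalue $b\beta$, where $\beta\neq-\mu$, take
\[ \zeta(\tau)=-\frac{\tau^\beta}{b}\int_{\tau_*}^\tau s^{-\beta}f_1(s)\,ds, \]
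with $\tau_*=\infty$ if $\beta>-\mu$ and $\tau_*=\tau_0$ otherwise. Then $\|\zeta\|_{0,\mu}+\|\zeta'\|_{0,\mu+1}\leq C\|f_1\|_{0,\mu+1}$. Now set
\[ h_1(\tau)=b\int_0^\infty e^{-bs}\zeta(\tau+s)\,ds. \]
This satisfies $h_1-h_1'/b=\zeta$. Differentiating under the integral, and using $h_1''=b(h_1'-\zeta')$, gives the first estimate.

For the second equation, extend $f_2$ to $\R\times\Sigma$ by reflecting in $\tau=\tau_0$ and cutting off, so that it vanishes for $\tau\leq\tau_0-1$. It lies in $L^2$, since $\nu>1$. The spectrum of $L$ is discrete and bounded above, so
\[ |-\xi^2-ib\xi+\lambda|\geq c(1+\xi^2+|\lambda|) \]
for all real $\xi$ and all nonzero eigenvalues $\lambda$. By the Fourier transform, $\cD_2:H^2\to L^2$ is an isomorphism on functions annihilated by $\pi_\cK$. Let $h_2=\cD_2^{-1}f_2$.

Conjugation by $\chi_s=1/\cosh(\kappa(\tau-s))$ changes $\cD_2$ by $O(\kappa)$ in operator norm. So for a small fixed $\kappa>0$ and all $s\geq\tau_0$,
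\[ \|\chi_sh_2\|_{L^2}\leq C\|\chi_sf_2\|_{L^2}\leq Cs^{-\nu}\|f_2\|_{0,\nu}. \]
The interior Schauder estimate on $[s-1,s+2]\times\Sigma$ completes the proof.
\end{proof}

\end{document}
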